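# The p-adic Simpson correspondence for principal bundles: moduli stacks in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth proper rigid space of any dimension and $G$ any algebraic group. We show that the moduli stacks of v-topological $G$-torsors and of $G$-Higgs bundles on $X$ are twists of one another. They become isomorphic on an étale cover of the Hitchin base, and their spaces of points are homeomorphic. This proves two conjectures of Heuer. We also determine which rigid groups with finitely many components admit a Simpson correspondence with the usual compatibilities, answering a question of Heuer–Werner–Zhang for these groups.

## 1. Introduction

Let $K$ be a complete algebraically closed extension of $\mathbb Q_p$. Let $X$ be a smooth proper rigid space over $K$, and $G$ a rigid group with Lie algebra $\mathfrak g$. Put $\Omega=\Omega^1_X(-1)$ and let $T$ be its dual.

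A $G$-Higgs bundle is an étale $G$-torsor $E$ with a section $\theta$ of $\mathrm{ad}(E)\otimes\Omega$ such that $\theta\wedge\theta=0$. Heuer [H2] introduced two v-stacks on affinoid perfectoid spaces $S$ over $K$:

$$\mathrm{Bun}_G(S)=\{G\text{-torsors on }(X\times S)_v\},\qquad \mathrm{Higgs}_G(S)=\{G\text{-Higgs bundles on }X\times S\}.$$

We address three problems.

1. **Twist conjecture** [H2, §1.3]. For reductive $G$, these stacks are canonically twists of one another over the Hitchin base.
2. **Continuity conjecture** [H2, §1.6]. The $p$-adic Simpson correspondence is a homeomorphism $|\mathrm{Bun}_{\mathrm{GL}_n}(K)|\cong|\mathrm{Higgs}_{\mathrm{GL}_n}(K)|$. These sets of isomorphism classes are topologised by testing on families over profinite sets.
3. **Question** [HWZ, Question 1.2]. For which rigid groups $G$ are $G$-torsors on $X_v$ equivalent to $G$-Higgs bundles?

### Previous results

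The equivalence of categories for $\mathrm{GL}_n$ is due to Faltings [Fal] for curves and to Heuer [H3] in general. It depends on a $B_{\mathrm{dR}}^+/\xi^2$-lift of $X$ and on an *exponential*, meaning a continuous homomorphism $\mathrm{Exp}\colon K\to1+\mathfrak m_K$ that splits $\log$.

Heuer–Xu [HX] proved both conjectures for curves. In higher dimension, Anschütz–Heuer–Le Bras [AHL] compared the stacks of *small* vector bundles in good reduction.

The Simpson gerbe of Bhatt–Zhang identifies v-vector bundles with twisted Higgs bundles in every dimension; see [Bh, §4] and [RC]. A proof by Petrov of its splitting property appears in [Bh, Theorem 4.3.2]. For $G=\mathrm{GL}_n$, Theorem A below is a counterpart in families of that theory.

Heuer–Werner–Zhang [HWZ] treated problem 3 for commutative groups and for linear algebraic groups. To my knowledge, the two conjectures were open for general $X$, and no criterion was known for general non-commutative rigid groups.

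### New results

For $x\in\mathfrak g$, let $G_x$ be its stabiliser under the adjoint action. The centre $Z_x$ of $G_x$ is a Zariski-closed rigid subgroup [LWWY, §2]. Let $\widehat Z_x$ be its open subgroup of topologically $p$-torsion elements. Consider two conditions.

- **(Z)** For every $x\in\mathfrak g$, the map of adic spaces $\log\colon\widehat Z_x\to\operatorname{Lie}Z_x$ is surjective.
- **(F)** $G(K)$ acts on $\mathfrak g/[\mathfrak g,\mathfrak g]$ through a finite group.

Condition (F) holds if $G$ has finitely many components or is commutative. Every algebraic group, affine or not, satisfies both conditions: $Z_x$ is then algebraic, so $[p]$ is surjective on its identity component.

For $G$ satisfying (F) and (Z) we define Hitchin maps from both stacks to a Zariski-closed subspace $\mathcal B$ of an affine space.

**Theorem A.** *Assume (F) and (Z). There are a Picard v-stack $\mathscr P$ over $\mathcal B$ acting on both stacks, a $\mathscr P$-torsor $\mathscr H$, and an equivalence*
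$$\mathscr H\times^{\mathscr P}\mathrm{Higgs}_G\xrightarrow{\ \sim\ }\mathrm{Bun}_G .$$
*No lift of $X$ and no exponential enters their definition. The torsor $\mathscr H$ is trivial on an étale cover $\mathcal B'\to\mathcal B$. Hence*
$$\mathrm{Higgs}_G\times_{\mathcal B}\mathcal B'\cong\mathrm{Bun}_G\times_{\mathcal B}\mathcal B'.$$

**Theorem B.** *Assume (F) and (Z), and choose a lift of $X$ and an exponential. For every continuous map $\Pi\to\mathcal B(K)$ from a profinite set, the pullbacks of the two stacks to $\underline\Pi$ are isomorphic, naturally in $\Pi$. In particular there is an equivalence*
$$\mathbb S\colon\mathrm{Higgs}_G(K)\to\mathrm{Bun}_G(K)$$
*which is a homeomorphism on isomorphism classes. For $\mathrm{GL}_n$, this homeomorphism is inverse to the bijection of* [H3].

A converse requires some compatibility to be imposed on the equivalence. Call an equivalence $\mathbb S$ from $G$-Higgs bundles to v-$G$-torsors a *Simpson correspondence* if it has the following properties.

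- **(S1)** For each $(E,\theta)$ there is, v-locally on $X$, an $\operatorname{Aut}(E,\theta)$-equivariant isomorphism $E\cong\mathbb S(E,\theta)$ carrying $\theta$ to the canonical Higgs field of §2.4.
- **(S2)** If $X$ is an elliptic curve and $E$ is trivial, then $\mathbb S(E,\theta)$ comes from a continuous representation of $\pi_1^{\text{ét}}(X)$.

**Theorem C.** *Assume (F). Then (Z) holds if and only if, for every complete algebraically closed $C/K$, the group $G_C$ has a Simpson correspondence on every smooth proper rigid space over $C$.*

The necessity of (Z) does not use (F). I do not prove sufficiency when (F) fails.

### Method

Long–Wang–Wu–Yi [LWWY], following Giraud, compare non-abelian gerbes by passing to the centre of the band, where a commutative comparison between the étale and v-topologies applies. We apply this idea to the automorphism group of a Higgs bundle.

We construct a commutative group $\mathcal A$ which depends only on the point of the Hitchin base and maps to the centre of that automorphism group. The two moduli problems then differ by a gerbe banded by an étale subsheaf of $\mathcal A$. Such a gerbe comes from the étale site, so it is enough to split it on geometric fibres.

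Twisting by a commutative group goes back to [Fal], [CZ], [H3] and [HX]. The use of the primitive comparison theorem to bring in the exponential follows [HX]. The new device is a bundle of compact groups in $\Omega$, which replaces the regular centraliser used for curves.

## 2. Conventions and quoted results

We regard rigid spaces as v-sheaves over $K$. This is fully faithful on smooth ones. A geometric point $\operatorname{Spa}(C,C^+)$ has *rank one* if $C^+=\mathcal O_C$.

**2.1. Rigid groups** ([Far], [H1, §3]). Rigid groups are smooth and separated. Near $0$ there is a local isomorphism $\exp\colon\mathfrak g\to G$ satisfying the Baker–Campbell–Hausdorff (BCH) formula. Its inverse extends to a conjugation-equivariant map $\log$ on the open subspace $\widehat G=\{g: g^{p^m}\to1\}$. For commutative $G$, this is an étale homomorphism with kernel $G[p^\infty]$.

Put $\mathbb D=\widehat{\mathbb G}_m$ and $\mu=\mu_{p^\infty}$, so that
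$$0\to\mu\to\mathbb D\xrightarrow{\log}\mathcal O\to0$$
is exact. We write $L^\vee=\operatorname{Hom}_{\rm cts}(L,\mu)$ for Pontryagin duals.

The *identity theorem* says that a Zariski-closed subset of a connected smooth rigid space containing a non-empty open is the whole space. In particular, maps from such a space to $G$ are determined by their germs. For maps from a perfectoid space to $G$, both equality and factorisation through a Zariski-closed subspace can be checked at rank one points.

**2.2. Diamonds** [S2]. We use the following facts.

- Being separated and étale is v-local on the target (10.11).
- A quasi-compact subsheaf of a spatial diamond is spatial (11.20).
- Étale sheaves have the same étale and v-cohomology (14.7, 14.8).
- Étale cohomology, including sections of sheaves of sets, turns cofiltered limits of spatial diamonds into colimits (14.9).

The v-sheaf $\mathcal O^+/p$ comes from the étale site [MW, §2].

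**2.3. Primitive comparison** [S1, Theorem 3.17]. For a proper, possibly singular, rigid space $W$ over $C$, the map
$$H^i(W,\mathbb F_p)\otimes\mathcal O_C/p\to H^i(W,\mathcal O^+/p)$$
is an almost isomorphism.

**2.4. Local theory** ([H2, §2 and Theorem 6.5], [HX, §4]). Let $Y$ be étale over $X\times S$, with $S$ perfectoid, and let $\nu\colon Y_v\to Y_{\text{ét}}$. Then $R^1\nu_*\mathcal O=\Omega$. So a $T$-torsor on $Y_v$ has a class $\mathrm{HT}\in\operatorname{End}(T)$, which determines it étale locally.

Every $G$-torsor $V$ on $Y_v$ has a functorial *canonical Higgs field* $\theta_V\in H^0(Y,\mathrm{ad}(V)\otimes\Omega)$. Étale torsors embed fully faithfully as those with $\theta_V=0$.

This field is computed as follows. A toric chart on $U\in Y_{\text{ét}}$ gives a tower $U_\infty\to U$ with group $\Delta\cong\mathbb Z_p^d$. The logarithmic coordinate vector fields give a homomorphism $\partial\colon\Delta\to T(U)$, normalised by $\mathrm{HT}(\partial_*U_\infty)=1$. For a small Higgs field $\vartheta\in\mathfrak g\otimes\Omega(U)$, let $V_\vartheta$ be the pushout of $U_\infty$ along $\gamma\mapsto\exp\vartheta(\partial\gamma)$. Then:

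- the canonical Higgs field of $V_\vartheta$ is $\vartheta$;
- every $V$ is étale locally of the form $V_\vartheta$;
- every $\vartheta$ becomes small at a finite level of the tower.

**2.5. Lifts.** The space $X$ has a $B_{\mathrm{dR}}^+/\xi^2$-lift [Gu, Proposition 7.4.4]. A lift defines the Higgs–Tate torsor, a $T$-torsor $\mathcal L$ on $X_v$ with $\mathrm{HT}(\mathcal L)=1$ [H3, §2].

## 3. Spectral lattices

Fix a compact subgroup $\Lambda\subset K$ containing $1$. In this section $T$ is any vector bundle on a v-sheaf $Y$, and $\Omega$ is its dual.

Let $b=t^n+b_1t^{n-1}+\dots+b_n$, with $b_i$ a section of $\operatorname{Sym}^i\Omega$. Assume that v-locally $b=\prod_j(t-\lambda_j)$ with $\lambda_j\in\Omega$. Let $\widetilde Y\subset\Omega^n$ be the sheaf of such ordered factorisations. The *spectral lattice* $\Sigma\subset\Omega$ is the image of
$$\underline{\Lambda^n}\times\widetilde Y\to\Omega,\qquad(a,\lambda)\mapsto\textstyle\sum_j a_j\lambda_j.$$

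Two factorisations differ by a permutation after a finite closed cover, which is a v-cover. So wherever a factorisation is given, $\Sigma$ is the image of a homomorphism from $\underline{\Lambda^n}$. In particular $\Sigma$ is a subgroup of $\Omega$. Over an affinoid perfectoid base it is a spatial diamond, by §2.2. Its fibre at a geometric point $s$ is $\underline L\times s$ for a compact subgroup $L\subset\Omega(s)$.

Define v-sheaves of commutative groups on $Y$ by
$$M=\mathcal Hom(\Sigma,\mu),$$
$$\mathcal A=\{(v,z)\in T\times\mathcal Hom(\Sigma,\mathbb D):\ \log z(\lambda)=\lambda(v)\text{ for all }\lambda\in\Sigma\}.$$
These constructions commute with base change.

**Lemma 3.1.**

1. *Every commutative extension of $\Sigma$ by $\mu$ splits v-locally on $Y$.*
2. *The sequence $0\to M\to\mathcal A\to T\to0$ is exact.*
3. *$M$ is étale over $Y$.*

*Proof.* We may assume that $Y$ is affinoid perfectoid and that $b$ is factorised.

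(1) The extension is a $\mu$-torsor on $\Sigma$, so it is étale over $\Sigma$. At a geometric point $s$, the space $\Sigma_s=\underline L\times s$ is strictly totally disconnected, so the torsor has a section there. The resulting symmetric cocycle $L^2\to\mu$ is locally constant, hence comes from a finite quotient of $L$. It is a coboundary because $\mu$ is divisible.

Thus there is an additive section over $\Sigma_s$. Write $s$ as the limit of its étale neighbourhoods and apply §2.2 to $\Sigma$ and $\Sigma\times_Y\Sigma$. The section extends to a neighbourhood, and it is additive on a smaller one.

(2) Given $v\in T$, apply (1) to the pullback of $\mathbb D\to\mathcal O$ along $\lambda\mapsto\lambda(v)$.

(3) $M$ is a subsheaf of the constant sheaf $(\Lambda^n)^\vee$. A character $\chi$ belongs to $M$ exactly off the image in $|Y|$ of
$$\{(a,y)\in\Lambda^n\times|Y|:\ \textstyle\sum_j a_j\lambda_j(y)=0,\ \chi(a)\ne1\}.$$
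This set is closed and $\Lambda^n$ is compact, so its image is closed. Hence $M$ is open in the constant sheaf. ∎

For a finite-dimensional $C$-vector space $W$ and a compact subgroup $L\subset W^*$, put
$$A_L=\{(v,z)\in W\times\mathcal Hom(\underline L,\mathbb D):\log z(\lambda)=\lambda(v)\}.$$
By the same proof, this is an $L^\vee$-torsor over the affine space $W$. The rank one fibres of $\mathcal A$ have this form. When $L$ is finitely generated over $\mathbb Z_p$, it is an analytic $p$-divisible group in the sense of [Far].

**Lemma 3.2.** *$A_L$ is a connected rigid group, étale over $W$.*

*Proof.* Fix a ball in $W$ around $0$. There is an open subgroup $L_0\subset L$ whose elements are bounded by $|p|^2$ on it. The condition $z(\lambda)=\exp\lambda(v)$ for $\lambda\in L_0$ reduces the torsor to the finite group $(L/L_0)^\vee$. So over each ball, $A_L$ is a disjoint union of finite étale covers.

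It follows that $A_L$ is representable and that its identity component is a torsor over $W$ under a subgroup $\Gamma\subset L^\vee$. If $\Gamma\neq L^\vee$, then $\Gamma$ kills some $\lambda\ne0$. The function $z(\lambda)$ then descends to a bounded function on $W$, which must be constant. This contradicts $\log z(\lambda)=\lambda$. ∎

## 4. The central action

Let $S$ be affinoid perfectoid. A *commuting family* over $S$ is a linear map $\theta\colon T\to\mathfrak g\otimes\mathcal O_S$ from a finite free module whose image is commutative.

**Definition 4.1.** A *linear model* of $G$ consists of a representation $\rho\colon\mathfrak g\to\mathfrak{gl}_n$ and a compact subgroup $\Lambda\subset K$ containing $1$, subject to two conditions.

1. The polynomial $\det(t-\rho(x))$ is $\operatorname{Ad}(G)$-invariant.
2. For a commuting family $\theta$, form $\mathcal A$ from $b=\det(t-\rho\theta)$. Then there is a morphism $e_\theta\colon\mathcal A\to G$ which, on each rank one fibre, equals $(v,z)\mapsto\exp\theta(v)$ near the origin.

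Here $b$ factorises v-locally, because the space of $\rho\theta$-stable full flags is proper and surjective over $S$.

By Lemma 3.2 and the identity theorem, $e_\theta$ is unique. For the same reason it is a homomorphism and satisfies
$$\operatorname{Ad}(e_\theta(a))\theta=\theta,\qquad e_{\operatorname{Ad}(g)\theta}=g\,e_\theta\,g^{-1}\quad(g\in G(S)).\tag{1}$$
Indeed, each of these identities holds near the origin of each rank one fibre. Thus $e_\theta$ maps $\mathcal A$ to the centre of the stabiliser of $\theta$.

**Proposition 4.2.** *If $G\subset\mathrm{GL}_n$ is Zariski closed, the inclusion together with any $\Lambda$ is a linear model.*

*Proof.* By the identity theorem it suffices to treat $\mathrm{GL}_n$. Let $S=\operatorname{Spa}(R,R^+)$ and $(v,z)\in\mathcal A(S)$. We construct an element of $\mathrm{GL}_n(R)$ which, at each rank one point, acts on the generalised $\lambda$-eigenspace of $\theta$ by
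$$z(\lambda)\exp\bigl(\theta(v)-\lambda(v)\bigr).\tag{2}$$
Such an element is unique, hence functorial, and it has the required germ. By uniqueness we may work v-locally. So assume $\theta$ is upper triangular, with diagonal entries $\lambda_1,\dots,\lambda_n$.

Let $I_j$ be the kernel of $\lambda_j\colon\operatorname{Sym}_RT\to R$. The ring $B=\operatorname{Sym}_RT/\prod_jI_j$ acts on $R^n$ through $\theta$. For large $m$, the series $\exp(p^mt)$ converges in the Banach algebra $R[t]/\prod_j(t-\lambda_j(v))$. Let $w\in B^\times$ be its image under $t\mapsto v$. After enlarging $m$, we have $z(\lambda_j)^{p^m}=\lambda_j(w)$ for all $j$.

Thus the $z(\lambda_j)$ are sections of the finite étale $B$-scheme $\{y^{p^m}=w\}$ over the closed subschemes $V(I_j)$, which cover $\operatorname{Spec}B$.

These sections agree on $V(I_i+I_j)=\operatorname{Spec}R/(\lambda_i-\lambda_j)$. Otherwise they would differ at a maximal ideal of $R$. Such an ideal is the support of a rank one point. At that point $\lambda_i=\lambda_j$ in $\Sigma$, so $z(\lambda_i)=z(\lambda_j)$.

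Sections of étale schemes descend along finite surjections. So these sections glue to an element $y\in B^\times$. Its action is given by (2), since $p^m$-th roots of units lift uniquely in local Artin $C$-algebras. ∎

**For the rest of §4 and in §5, fix a linear model of $G$.** Section 8 shows that one exists under (F) and (Z).

### The Hitchin base

The map $\Omega^n\to\bigoplus_{i=1}^n\operatorname{Sym}^i\Omega$ given by $(\lambda_j)\mapsto\prod_j(t-\lambda_j)$ is finite. Let
$$\mathcal B\subset\bigoplus_{i=1}^nH^0(X,\operatorname{Sym}^i\Omega)\otimes\mathbb G_a$$
be the reduced Zariski-closed locus of those $b$ whose value at every point of $X(K)$ lies in its image.

Over $Y=X\times\mathcal B$, the space $\widetilde Y$ is a rigid space, finite over $Y$. It is surjective on classical points, hence surjective. So §3 gives $\Sigma$, $M$ and $\mathcal A$ on $X\times\mathcal B$. We write $\Sigma_b$ and $\mathcal A_b$ for their pullbacks along $b\colon S\to\mathcal B$.

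By a *pair* on $X\times S$ we mean a v-$G$-torsor $V$ together with an arbitrary Higgs field $\theta$. It defines a point $b=\det(t-\rho\theta)\in\mathcal B(S)$. We say that the pair has *weight* $\epsilon\in\{0,1\}$ if $\theta_V=\epsilon\theta$.

By §2.4, pairs of weight $0$ form $\mathrm{Higgs}_G(S)$, and pairs of weight $1$ form $\mathrm{Bun}_G(S)$. This defines both Hitchin maps.

### Twisting

By (1), the maps $e_\theta$ glue to an action of $\mathcal A_b$ on every pair over $b$. This action commutes with all local isomorphisms of pairs. Hence $\mathcal A_b$-torsors $P$ on $(X\times S)_v$ act on pairs over $b$ by
$$P\star(V,\theta)=(P\times^{\mathcal A_b}V,\ \theta).$$
The action is associative, so $P\star-$ is an equivalence with inverse $P^{-1}\star-$.

We say that $P$ has *weight* $c\in\mathbb Z$ if its induced $T$-torsor has $\mathrm{HT}=c$.

**Lemma 4.3.** *If $(V,\theta)$ has weight $\epsilon$ and $P$ has weight $c$, then the canonical Higgs field of $P\times^{\mathcal A_b}V$ is $(\epsilon+c)\theta$.*

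*Proof.* The claim is étale local. By §2.4, we may assume on a toric $U$ that $V=V_{\epsilon\vartheta}$, with $\theta$ induced by $\vartheta$. We may also assume that the $T$-torsor induced by $P$ is $(c\partial)_*U_\infty$.

On a small ball $T^0\subset T|_U$, the map $\mathcal A_b\to T$ has the additive section
$$\sigma(v)=(v,\lambda\mapsto\exp\lambda(v)).$$
For $T^0$ small enough, $e_\vartheta\circ\sigma=\exp\circ\,\vartheta$ by the identity theorem. After going up the tower, $\partial(\Delta)\subset T^0$.

Now $P$ and $(\sigma\circ c\partial)_*U_\infty$ lift the same $T$-torsor, so they differ by an $M$-torsor. By Lemma 3.1(3) and §2.2, that torsor is étale locally trivial. So étale locally, $P\times^{\mathcal A_b}V$ is the pushout of $U_\infty$ along
$$\gamma\mapsto\exp(c\,\vartheta(\partial\gamma))\exp(\epsilon\,\vartheta(\partial\gamma)).$$
This is $V_{(\epsilon+c)\vartheta}$. Going further up the tower makes $(\epsilon+c)\vartheta$ small, and §2.4 applies. ∎

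## 5. Splitting the central gerbe

Fix $\mathcal L$ as in §2.5. Its lifts to $\mathcal A$-torsors form a gerbe banded by $M$, and each lift has weight $1$.

In the next two statements, $S=\underline\Pi\times\operatorname{Spa}(C,C^+)$ with $\Pi$ profinite and $C$ algebraically closed, and $b\in\mathcal B(S)$. Let $\Sigma_b^k$ be the $k$-th fibre power over $X\times S$. Let $\underline C$ be the sheaf of continuous $C$-valued functions.

**Lemma 5.1.** *For every $k\geq 1$, the map $R\Gamma_v(\Sigma_b^k,\underline C)\to R\Gamma_v(\Sigma_b^k,\mathcal O)$ is an isomorphism.*

*Proof.* Let $Z$ be strictly totally disconnected over $(C,C^+)$. Its base change to $(C,\mathcal O_C)$ is strictly totally disconnected, with the same components and the same ring of functions. By v-descent, neither side of the map changes under this base change. So assume $C^+=\mathcal O_C$.

Consider the v-cover $W_0=\underline{\Lambda^{nk}}\times\widetilde Y_b\to\Sigma_b^k$ and its Čech nerve $W_\bullet$. It suffices to prove the assertion for each $W_m$.

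The space $W_m$ is closed in $\underline{\Lambda^{nk(m+1)}}\times\widetilde Y_b^{\,m+1}$, so it is a spatial diamond. It maps to the profinite set
$$\Pi'=\Lambda^{nk(m+1)}\times\Pi.$$
Over a point of $\Pi'$, the equations defining $W_m$ are linear equations in the $\lambda_j$ with constant coefficients. Each fibre is therefore a rigid space finite over $X_C$, and in particular proper.

Push the map $\underline{\mathcal O_C/p}\to\mathcal O^+/p$ forward from $W_m$ to $\Pi'$, in the derived sense. By §2.2, stalks are computed on the fibres. By §2.3, the cone has almost zero stalks. Global sections on a profinite set are exact, so
$$R\Gamma(W_m,\mathcal O_C/p)\to R\Gamma(W_m,\mathcal O^+/p)$$
is an almost isomorphism. The same follows modulo $p^r$ by induction. Take the derived limit over $r$, and then invert $p$, using that $W_m$ is quasi-compact and quasi-separated. ∎

**Proposition 5.2.** *An exponential for $C$ determines a lift $P_b$ of $\mathcal L$ to an $\mathcal A_b$-torsor on $X\times S$, naturally in $\Pi$.*

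*Proof.* The pushouts $\lambda_*\mathcal L$, for $\lambda\in\Sigma_b$, form an extension of commutative groups over $X\times S$:
$$0\to\mathcal O\to\mathcal E\to\Sigma_b\to0.$$
A local section $\ell$ of $\mathcal L$ gives a splitting $s_\ell$, and $s_{\ell+v}(\lambda)=s_\ell(\lambda)+\lambda(v)$.

A commutative extension of $\Sigma_b$ by a sheaf $F$ is the same as an $F$-torsor on $\Sigma_b$ with an addition law. The law is an isomorphism of torsors on $\Sigma_b^2$. Commutativity and associativity are equalities of morphisms on $\Sigma_b^2$ and $\Sigma_b^3$.

By Lemma 5.1, $\underline C$-torsors and $\mathcal O$-torsors form equivalent groupoids on all three spaces. So $\mathcal E$ reduces to an extension $\mathcal E_0$ of $\Sigma_b$ by $\underline C$, uniquely up to unique isomorphism.

Push $\mathcal E_0$ out along $\mathrm{Exp}\colon\underline C\to\mathbb D$. This gives an extension $\widetilde{\mathcal E}$ of $\Sigma_b$ by $\mathbb D$ with $\widetilde{\mathcal E}/\mu=\mathcal E$. Define
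$$P_b=\{(\ell,\tilde s):\ \ell\in\mathcal L,\ \ \tilde s\colon\Sigma_b\to\widetilde{\mathcal E}\text{ a homomorphism lifting }s_\ell\}.$$
The group $\mathcal A_b$ acts simply transitively on sections by $(\ell,\tilde s)\mapsto(\ell+v,z\tilde s)$.

Given $\ell$, the choices of $\tilde s$ are the splittings of an extension of $\Sigma_b$ by $\mu$. They exist locally by Lemma 3.1(1). So $P_b$ is a torsor lifting $\mathcal L$. Naturality follows from the uniqueness of $\mathcal E_0$. ∎

### Proof of Theorem A, given a linear model

For $b\colon S\to\mathcal B$, let $\mathscr P(S)$ and $\mathscr H(S)$ be the groupoids of $\mathcal A_b$-torsors on $(X\times S)_v$ of weights $0$ and $1$ respectively. The weight can be checked v-locally on $S$, so these are v-stacks. The Picard stack $\mathscr P$ acts on $\mathscr H$, which is a $\mathscr P$-torsor provided it has local sections.

By Lemma 4.3, $\mathscr P$ acts on both moduli stacks, and twisting defines a $\mathscr P$-balanced morphism
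$$\mathscr H\times_{\mathcal B}\mathrm{Higgs}_G\to\mathrm{Bun}_G.$$
For each section $P$ of $\mathscr H$, the functor $P\star-$ is an equivalence. Indeed, $P^{-1}\star-$ takes weight $1$ to weight $0$ by the same lemma.

It remains to find sections of $\mathscr H$ étale locally. The obstruction to lifting $\mathcal L$ is a class
$$o\in H^2_v(X\times\mathcal B,M)=H^2_{\text{ét}}(X\times\mathcal B,M).$$
Given a point of $\mathcal B$, write a geometric point $s=\operatorname{Spa}(C,C^+)$ above it as the limit of its affinoid étale neighbourhoods $U$. By §2.2,
$$H^2(X\times s,M)=\varinjlim_U H^2(X\times U,M).$$
The field $C$ has an exponential, because $\mu$ is divisible. So $o$ vanishes on $X\times s$ by Proposition 5.2, and therefore on some $X\times U$. A lift of $\mathcal L$ on $X\times U$ is a section of $\mathscr H$ over $U$. ∎

**The reductive case.** Take $\rho$ to be a faithful algebraic representation and $\Lambda=\mathbb Z_p$. Our Hitchin maps then factor through those of [H2]. Twisting does not change a pair v-locally, so it preserves all invariant polynomials. Hence Theorem A holds over the preimage of $\mathcal B$ in the Hitchin base of [H2], and both stacks are empty outside that closed subspace.

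Every algebraic representation is a subquotient of a sum of tensor products of $\rho$ and its dual. So the spectral lattice of a pair is the $\mathbb Z_p$-span of the eigenvalues of $\theta$ in all algebraic representations. The twist is therefore independent of $\rho$. This proves the twist conjecture.

### Proof of Theorem B, given a linear model

For $b\colon\underline\Pi\to\mathcal B$, the torsor $P_b$ of Proposition 5.2 trivialises $\mathscr H$ over $\underline\Pi$, naturally in $\Pi$. This gives the asserted isomorphisms of stacks. In particular it gives equivalences
$$\mathrm{Higgs}_G(\underline\Pi)\cong\mathrm{Bun}_G(\underline\Pi)$$
compatible with restriction to the points of $\Pi$.

On each side, the topology is the finest one making all maps from profinite sets that arise from families continuous. The two collections of maps correspond under $\mathbb S$, so $\mathbb S$ is a homeomorphism. Since we have isomorphisms of stacks, the argument also applies to the sheaves of isomorphism classes used in [HX].

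The assertion about $\mathrm{GL}_n$ is proved next.

## 6. Comparison with Heuer's functor

Let $(E,\theta)$ be a Higgs vector bundle on $X$. Let $R$ be the image of $\operatorname{Sym}T\to\mathcal End(E)$, with tautological map $\tau\colon T\to R$. Let $f\colon X'=\operatorname{Spa}R\to X$, and let $\mathcal R$ be the pullback of $R$ to the ringed pro-étale site.

We recall the construction in [H3, §§1–3]. The Picard functor $\mathbf{Pic}_{\mathcal R}$ on smooth rigid spaces is an extension of $H^0(X,R\otimes\Omega)\otimes\mathbb G_a$ by $\mathbf{Pic}_{X'}$. The lift of $X$ defines a reduction $Q\subset\mathbf{Pic}_{\mathcal R}$ of this extension to $\mathbf{Pic}_{X'}[p^\infty]$. It is a rigid group, given near the origin by $\tau'\mapsto\exp(\tau'_*\mathcal L)$.

Heuer twists $E$ by an invertible $\mathcal R$-module of class $\mathrm{Exp}_Q(\tau)$. Here $\mathrm{Exp}_Q$ is the exponential of [HWZ, Theorem 6.12]. It is natural in commutative locally $p$-divisible rigid groups, and it equals $\mathrm{Exp}$ on $\mathbb G_m$. We show that our twist has the same class.

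Let $\widehat{\mathcal R}^\times\subset\mathcal R^\times$ be the topologically $p$-torsion units. The logarithm $\widehat{\mathcal R}^\times\to\mathcal R$ is surjective with kernel $f_*\mu$. Hence
$$\widehat{\mathcal R}^\times=\mathcal R\times_{f_*\mathcal O}f_*\mathbb D.$$
Lifting an $\mathcal R$-torsor to $\widehat{\mathcal R}^\times$ is equivalent to lifting the induced $\mathcal O$-torsor on $X'$ to $\mathbb D$. Indeed, since $f$ is finite, restriction is a morphism of gerbes banded by $f_*\mu$. The same holds after taking the product with a smooth rigid space.

As a v-sheaf, $X'$ is contained in $\Sigma_b$. So $(v,z)\mapsto(\tau(v),z|_{X'})$ defines a homomorphism $\mathcal A_b\to\widehat{\mathcal R}^\times$, which induces $e_\theta$ by (2). The torsor $P_b$ is pro-étale locally trivial, by the proof of Lemma 4.3. Consequently $\mathbb S(E,\theta)$ is the twist of $E$ by the lift of $\tau_*\mathcal L$ that corresponds to $\mathrm{Exp}_*(\mathcal E_0|_{X'})$.

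We have $H^1(X',\underline K)=H^1(X',\mathbb Z_p)\otimes K$. So $\mathcal E_0|_{X'}$ reduces to an $\underline L$-torsor $\mathbb L$ for some finitely generated $\mathbb Z_p$-module $L\subset K$. For $(t,z)\in A_L$, the torsor $z_*\mathbb L$ determines a lift of $t\cdot\tau_*\mathcal L$. This defines a homomorphism
$$j\colon A_L\to\mathbf{Pic}_{\mathcal R},$$
and our twist has class $j(1,\mathrm{Exp}|_L)$.

Near the origin, $j$ equals $\exp(t\,\tau_*\mathcal L)$. To see this, note that the two lifts differ by a $\mu$-torsor on the product of $X'$ with a disc. That torsor is trivial at $t=0$, hence on a smaller disc.

Every point of $A_L$ has a $p$-power multiple near the origin. The quotient
$$\mathbf{Pic}_{\mathcal R}/Q=\mathbf{Pic}_{X'}/\mathbf{Pic}_{X'}[p^\infty]$$
has no $p$-torsion, so $j$ factors through $Q$. Naturality for the characters $z\mapsto z(\lambda)$ gives $\mathrm{Exp}_{A_L}(1)=(1,\mathrm{Exp}|_L)$. Naturality for $j$ then gives
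$$j(1,\mathrm{Exp}|_L)=\mathrm{Exp}_Q(\tau).$$
This proves the last assertion of Theorem B, and with it the continuity conjecture. ∎

## 7. Centres and one-parameter subgroups

Call $x\in\mathfrak g$ *integrable* if it is the derivative of a homomorphism $A_L\to G$ for some compact subgroup $L\subset K$. Here $A_L$ is one-dimensional.

**Lemma 7.1.** *Let $N$ be a rigid group whose identity component $N^0$ is central, and let $x\in\operatorname{Lie}N$. Suppose that the image of*
$$Y=\{(t,g)\in\mathbb G_a\times\widehat N:\log g=tx\}\longrightarrow\mathbb G_a$$
*contains all rank one points. Then $x$ is integrable in $N$.*

*Proof.* **Step 1: a covering group of $\mathbb G_a$.** The part $A'\subset Y$ lying over $N^0$ is a commutative group, étale over $\mathbb G_a$. The part lying over any other component of $N$ is either empty or a translate of $A'$ by a $K$-point. So the image $U$ of $A'$ is an open subgroup whose $K$-translates contain all rank one points.

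Fix a closed disc around $0$ with radius in $|K^\times|$. Some translate of $U$ contains its Gauss point. That translate then contains a set $U_1$ obtained from the disc by removing finitely many residue classes. Hence $U$ contains $U_1-U_1$, which is the whole disc.

Thus $A'\to\mathbb G_a$ is surjective. It is a torsor under its kernel $\Gamma$, a discrete $p$-power torsion group. Over each closed disc it reduces to a finite subgroup of $\Gamma$.

**Step 2: additive $\mu$-torsors.** For $\lambda\in K$, let $F_\lambda$ be the $\mu$-torsor $\{\log z=\lambda t\}$ on $\mathbb G_a$. It is additive in $\lambda$. On the disc $|t|\le r$, it is trivial if $|\lambda|r\le|p|^2$, and only if $|\lambda|r\le1$.

Let $\chi\in\Gamma^\vee$. We claim that there is a unique $\lambda(\chi)\in K$ with $\chi_*A'\cong F_{\lambda(\chi)}$ on every disc.

Work on a disc of radius $r$, rescaled to radius $1$. By Kummer theory, $\chi_*A'$ is induced by $\{y^{p^m}=f(t)\}$ for a unit $f$ with $f(0)=1$. Since $A'$ is a group,
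$$f(s+t)=f(s)f(t)\,c(s,t)^{p^m}$$
for a unit $c$. Taking the logarithmic derivative in $s$ at $s=0$ gives
$$f'/f=f'(0)+p^mw,\qquad\|w\|\le1.$$
On $|t|\le|p|^2$, the function $u=\exp\int_0^tw$ converges, and $\log(fu^{-p^m})=f'(0)\,t$. There $y\mapsto y/u$ identifies the torsor with $F_{f'(0)/p^m}$.

Undoing the rescaling, we obtain for every $r$ an element $\lambda_r$ with $\chi_*A'\cong F_{\lambda_r}$ on $|t|\le r$. For $r'\geq r$ we have $|\lambda_{r'}-\lambda_r|\le1/r$. The limit $\lambda(\chi)$ has the claimed property, by the triviality bounds above.

**Step 3: conclusion.** The map $\lambda\colon\Gamma^\vee\to K$ is additive. It is continuous: if $\chi$ kills the finite structure group over the disc of radius $r$, then $|\lambda(\chi)|\le1/r$. Let $L$ be its compact image.

Push $A_L$ out along the dual map $L^\vee\to\Gamma$. The resulting $\Gamma$-torsor and $A'$ have the same pushout along every $\chi$, so they are isomorphic on every disc. The isomorphisms that preserve the origins are unique, so they glue.

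We obtain a map $A_L\to A'\to N$ with germ $\exp(tx)$. It is a homomorphism by the identity theorem. ∎

**Corollary 7.2.** *Condition (Z) holds if and only if every $x\in\mathfrak g$ is integrable.*

*Proof.* We have $x\in\operatorname{Lie}Z_x$. So (Z) implies integrability, by Lemma 7.1 with $N=Z_x$.

Conversely, a homomorphism $A_L\to G$ with derivative $y\in\operatorname{Lie}Z_x$ lands in $Z_x$ by the identity theorem. It therefore lands in $\widehat Z_x$, and its logarithm is $(t,z)\mapsto ty$. Letting $y$ run through a basis of $\operatorname{Lie}Z_x$ gives (Z). ∎

For example, the non-algebraic group $\mathbb G_a\rtimes\mathbb D$ satisfies (Z), by formula (2). The group $\mathrm{GL}_n(\mathcal O^+)$ does not when $n\ge2$, since $\exp(tx)$ is unbounded for nilpotent $x\neq0$.

## 8. Existence of linear models

In this section we assume (F) and (Z), and we construct a linear model. This completes the proofs of Theorems A and B.

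Let $\mathfrak h\subset\mathfrak g$ be a nilpotent subalgebra. Let $L\subset\mathfrak h^*$ be a compact subgroup consisting of Lie algebra characters. Call $L$ *admissible* if the germ of $\exp\colon\mathfrak h\to G$ extends to a morphism $\psi\colon A_L\to G$.

**Lemma 8.1.** *There is a smallest admissible group $L_{\mathfrak h}$. It has the following properties.*

1. *For a subalgebra $\mathfrak h'\subset\mathfrak h$, the group $L_{\mathfrak h'}$ is the restriction of $L_{\mathfrak h}$.*
2. *If $y\in\mathfrak g$ normalises $\mathfrak h$, then $L_{\mathfrak h}$ vanishes on $[y,\mathfrak h]$.*

*Proof.* Suppose first that an admissible $L$ exists. Give $A_L$ the group law $(x,z)(x',z')=(x*x',zz')$, where $*$ is the BCH product. Then $\psi$ is a homomorphism, by the identity theorem.

For a closed subgroup $L'\subset L$ we have $A_{L'}=A_L/(L/L')^\vee$. So $L'$ is admissible if and only if $\psi$ kills $(L/L')^\vee$. Any two admissible groups are contained in a third. Hence there is a smallest one, and it is characterised by the injectivity of $\psi$ on $L^\vee$.

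For (1), let $L'$ be the restriction of $L_{\mathfrak h}$ to $\mathfrak h'$. The natural map $A_{L'}\to A_{L_{\mathfrak h}}$ is injective on $L'^\vee$. So $L'$ is admissible and minimal.

For (2), conjugation by $\exp(sy)$ preserves $L_{\mathfrak h}$ for small $s\in K$. So for $\chi\in L_{\mathfrak h}$ and $x\in\mathfrak h$, the analytic function $s\mapsto\chi(e^{s\,\mathrm{ad}\,y}x)$ takes values in a compact set. The image of a non-constant analytic function contains a disc, and discs in $K$ are not compact. Hence the function is constant, and $\chi([y,x])=0$.

We prove existence by induction on $\dim\mathfrak h$. Write $\mathfrak h=\mathfrak h'\oplus Kx$ with $\mathfrak h'$ an ideal. The group $L_{Kx}$ exists by Corollary 7.2. Extend the elements of $L_{\mathfrak h'}$ and $L_{Kx}$ by zero on the other summand. By (2) for $\mathfrak h'$, they are characters of $\mathfrak h$. Let $L$ be the sum of these two groups.

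The isomorphism of varieties $(h',tx)\mapsto h'*tx$ lifts to an isomorphism $A_{L_{\mathfrak h'}}\times A_{L_{Kx}}\cong A_L$. The product of the two maps to $G$ extends $\exp$, so $L$ is admissible. ∎

Let $\mathfrak r$ be the radical of $\mathfrak g$, let $\mathfrak s$ be a Levi subalgebra, and put $\mathfrak n=[\mathfrak g,\mathfrak r]$. Then
$$\mathfrak g':=[\mathfrak g,\mathfrak g]=\mathfrak n\rtimes\mathfrak s,$$
and $\mathfrak n$ acts nilpotently in every finite-dimensional representation of $\mathfrak g$. Let $G'=\mathbf N\rtimes\mathbf S$ be the algebraic group with Lie algebra $\mathfrak g'$, where $\mathbf N$ is unipotent and $\mathbf S$ is simply connected semisimple.

**Lemma 8.2.** *The germ $\exp_G\circ\log_{G'}$ extends to a morphism $\varphi\colon G'\to G$.*

*Proof.* We first show that $L_{\mathfrak n}=0$. Let $\mathfrak h$ be a Cartan subalgebra of $\mathfrak r$. We have $\mathfrak r=\mathfrak h+\mathfrak n$ and $[\mathfrak s,\mathfrak r]=[\mathfrak s,[\mathfrak s,\mathfrak r]]$. Therefore
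$$\mathfrak n=[\mathfrak g,\mathfrak n]+[\mathfrak h,\mathfrak h].$$
The group $L_{\mathfrak n}$ vanishes on the first summand by Lemma 8.1(2). By Lemma 8.1(1), its restriction to the second summand equals that of $L_{\mathfrak h}$, which is zero.

Lemma 8.1(2) also gives $L_{Ke}=0$ for each root vector $e$ of $\mathfrak s$. So $\exp_G$ extends to all of $\mathfrak n$ and to each line $Ke$.

Take a finite sequence of root vectors $e_j$ and put $W=\mathfrak n\times\prod_jKe_j$. Products of exponentials define maps $\pi\colon W\to G'$ and $\phi\colon W\to G$. The left-invariant Maurer–Cartan forms satisfy $\phi^*\omega_G=\pi^*\omega_{G'}$ near $0$, hence everywhere.

For a suitable sequence, $\pi$ has an algebraic section $s$ over the open set $\mathcal C=\mathbf N\cdot(\text{big cell of }\mathbf S)$. Indeed, the maximal torus of $\mathbf S$ is the product of the images of the simple coroots, and
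$$\alpha^\vee(t)=w_\alpha(t)w_\alpha(-1),\qquad w_\alpha(t)=x_\alpha(t)\,x_{-\alpha}(-t^{-1})\,x_\alpha(t).$$
Thus $f=\phi\circ s$ solves the equation $f^*\omega_G=\omega_{G'}$ on $\mathcal C$.

Two solutions on a connected open set differ by a left translation. By translating $f$, we get a solution on $g\,\mathcal C$ for each $g\in G'(K)$. Normalise it to agree with $f$ on the connected set $\mathcal C\cap g\,\mathcal C$. These solutions glue by the identity theorem. Translate the result so that $\varphi(1)=1$. It then agrees with the given germ, which solves the same equation. ∎

**Proposition 8.3.** *$G$ has a linear model.*

*Proof.* Choose a basis $x_1,\dots,x_r$ of a complement of $\mathfrak g'$ in $\mathfrak g$. Let $c_1,\dots,c_r$ be the dual characters of $\mathfrak g$. Let $\rho_0$ be the direct sum of:

- a faithful representation of $\mathfrak g$, which exists by Ado's theorem;
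- a faithful representation of $\mathbf S$, viewed as a representation of $\mathfrak g/\mathfrak r$;
- the characters $c_i$.

Every irreducible representation of $\mathfrak g$ is the tensor product of a character and an irreducible representation of $\mathfrak g/\mathfrak r$. There are finitely many of the latter in each dimension. So by (F), the semisimplification of $\rho_0$ has a finite $G(K)$-orbit.

Let $\rho$ be a direct sum of conjugates of $\rho_0$, one for each element of that orbit, including $\rho_0$ itself. Its characteristic polynomial is invariant under $G(K)$, hence under $G$. Its restriction to $\mathfrak g'$ integrates to a closed immersion $G'\subset\mathrm{GL}_n$.

Choose a compact subgroup $\Lambda\subset K$ containing $1$, the eigenvalues of all $\rho(x_i)$, and the values of $L_{Kx_i}$ on $x_i$. There are then homomorphisms
$$\psi_i\colon A_\Lambda\to G,\qquad\psi_i'\colon A_\Lambda\to\mathrm{GL}_n$$
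with derivatives $x_i$ and $\rho(x_i)$. The second is given by formula (2).

Let $\theta$ be a commuting family. Each $\theta_i=c_i\circ\theta$ is a root of $\det(t-\rho\theta)$, so $\Lambda\theta_i\subset\Sigma$. We obtain homomorphisms
$$q_i\colon\mathcal A\to A_\Lambda,\qquad(v,z)\mapsto\bigl(\theta_i(v),\ a\mapsto z(a\theta_i)\bigr).$$
Using Proposition 4.2, put
$$u=e_{\rho\theta}\cdot\bigl((\psi_1'q_1)\cdots(\psi_r'q_r)\bigr)^{-1}\colon\ \mathcal A\to\mathrm{GL}_n.$$
Near the origin of a rank one fibre, $u=\exp\rho(\beta)$, where
$$\beta=\theta(v)*(-\theta_r(v)x_r)*\dots*(-\theta_1(v)x_1).$$
This element lies in $\mathfrak g'$. By the identity theorem, $u$ factors through $G'$. Define
$$e_\theta=(\varphi\circ u)\cdot(\psi_1q_1)\cdots(\psi_rq_r).$$
By the BCH formula in $G$, its germ on each rank one fibre is $\exp\theta(v)$. ∎

## 9. Proof of Theorem C

**Sufficiency.** A linear model of $G$ is also one of $G_C$. So §5 gives an equivalence $\mathbb S(E,\theta)=P_b\star(E,\theta)$ over $C$. A local section of $P_b$ provides the isomorphism required in (S1).

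For (S2), let $X$ be an elliptic curve and $E$ trivial, and trivialise $\Omega$ by an invariant form. Then $\theta$ is constant, and $\Sigma_b=\underline L\times X$ for a compact subgroup $L\subset C$.

By primitive comparison, $\mathcal L$ reduces to a $\underline C$-torsor $\mathbb L$ given by a continuous homomorphism $\pi_1(X)\to C$. By uniqueness, $\mathcal E_0$ is the family $\lambda\mapsto\lambda_*\mathbb L$. So $P_b$ is the pushout of $\mathbb L$ along
$$C\to A_L(C),\qquad t\mapsto(t,\lambda\mapsto\mathrm{Exp}(\lambda t)).$$
Hence $\mathbb S(E,\theta)$ comes from the representation $\pi_1(X)\to C\to A_L(C)\to G(C)$.

**Necessity.** Fix $x\in\mathfrak g$ and let $\mathfrak g_x$ be its centraliser. Let $N\subset G$ be the closed subgroup fixing $\mathfrak g_x$ pointwise. Then $x\in\operatorname{Lie}N\subset\mathfrak g_x$. So $N$ acts trivially on its own Lie algebra, and $N^0$ is central in $N$. We verify the hypothesis of Lemma 7.1.

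Let $C/K$ be complete and algebraically closed, and let $t\in C$. Let $X$ be a Tate curve over $C$, with fundamental group $\pi$ and universal pro-finite-étale cover $\widetilde X$. By §2.3 and passage to the limit, $\mathcal O(\widetilde X)=C$. Choose a generator $\gamma$ of $\mathbb Z_p(1)\subset\pi$. Let $\omega$ be the invariant form with $\omega(\partial\gamma)=1$ on the unit circle.

Let $V$ be the image under $\mathbb S$ of the trivial torsor with Higgs field $tx\otimes\omega$. By (S2), $V$ comes from a continuous homomorphism $r\colon\pi\to G(C)$. Therefore
$$H^0(X,\mathrm{ad}\,V)=\mathfrak g_C^{\,\pi}.$$
Computing by §2.4 on a finite Kummer cover of the unit circle gives $\theta_V=\log r(\gamma)\otimes\omega$.

Trivialise $V$ over $\widetilde X$. By (S1), there is a section $g$ of $G$ on a v-cover of $\widetilde X$ such that
$$\operatorname{Ad}(g)(tx)=\log r(\gamma),\qquad\mathbb S(h)=ghg^{-1}\quad\text{for all }h\in G_x(C).$$

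Any two local isomorphisms as in (S1) differ by an element commuting with $G_x(C)$. Such an element commutes with $\exp(y)$ for all small $y\in\mathfrak g_x$, so it fixes $\mathfrak g_x$ pointwise. Hence, for $y\in\mathfrak g_x$, the sections $\operatorname{Ad}(g)y$ glue to a global section of $\mathrm{ad}\,V$. They are therefore fixed by $r(\pi)$.

Evaluate at a rank one geometric point of the cover. The element $g^{-1}r(\gamma)g$ lies in $\widehat N$ and has logarithm $tx$. Since $C$ and $t$ were arbitrary, Lemma 7.1 shows that $x$ is integrable. Corollary 7.2 now gives (Z). ∎
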